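# Real-analytic strictly convex billiards with positive metric entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are convex billiard tables with real-analytic boundary, positive curvature and positive metric entropy. Such tables are $C^\infty$-dense among all smooth convex tables of positive curvature; in particular they exist arbitrarily close to the circle. Each of our tables has a hyperbolic ergodic component with nonempty interior, which coexists with Lazutkin's invariant curves.

## 1. Introduction

A *table* is a bounded convex planar domain whose boundary is $C^\infty$ and has positive curvature. We identify it with its support function $h\in C^\infty(\mathbb R/2\pi\mathbb Z)$, so that $h+h''>0$. If $h$ is real-analytic, so is the boundary. The billiard map $B$ acts on the oriented lines crossing the table and preserves the Liouville measure.

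Lazutkin [La] proved that every table has a positive-measure set of invariant curves, so no table is ergodic. It is a long-standing problem whether a table can nevertheless have positive metric entropy, that is, a positive Lyapunov exponent on a set of positive measure. The problem is recorded as open in [A1]. It is the billiard case of the coexistence problem for twist maps, the first problem in Katok's list [K2].

### Previous results

*Singular boundaries.* Bunimovich [Bu] and Wojtkowski [Wo] found hyperbolic billiards with focusing arcs. Strictly convex examples are the asymmetric lemons, whose hyperbolicity is due to Bunimovich–Zhang–Zhang [BZZ] and Jin–Zhang [JZ]. For a class of lemons, Fan and Hasselblatt proved uniform hyperbolicity of a return map [FH1] and then the Bernoulli property [FH2]. All these domains have corners, cusps or jumps of curvature.

*Smooth boundaries.* Generic smooth tables have positive *topological* entropy [Ch, XZ]; see [A2] for analytic tables. These results produce horseshoes, which have measure zero. Callis [Ca] used homoclinic tangencies to produce highly degenerate periodic orbits.

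*Other systems.* Berger and Turaev [BT] proved that a smooth area-preserving surface map with a nonhyperbolic periodic point can be $C^\infty$-perturbed to have positive metric entropy. This was recently carried over to smooth metrics near the round sphere [A3]. Berger [Be] constructed analytic surface maps with coexisting chaotic and elliptic behaviour. Positive metric entropy for the standard map at large parameters was proved in a preprint of OpenAI and, quantitatively, by Slijepčević; see [Sl]. None of these results applies to billiards.

### The result

**Theorem.** *Let $h_0$ be a table, $r\ge2$ and $\varepsilon>0$. There are a real-analytic table $h$ with $\|h-h_0\|_{C^r}<\varepsilon$, an integer $n\geq 1$ and a compact set $S$ in the phase space of $h$ such that:*

1. *$S$ is a disc with three holes, bounded by four real-analytic curves, and $B^n(S)=S$;*
2. *$B^n|_S$ has nonzero Lyapunov exponents almost everywhere and is Bernoulli with respect to the normalized Liouville measure.*

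*In particular, the billiard map and the billiard flow of $h$ have positive metric entropy.*

The last assertion follows from item 2 and Abramov's formula. To our knowledge, the existence of even one $C^\infty$ table with positive metric entropy is new. We do not claim that positive entropy is generic, nor that the approximation holds in a fixed analytic norm.

### Method

We follow the strategy of Berger and Turaev: approximate a model chaotic island by a renormalized iterate, then restore the invariance of its boundary exactly. Their perturbations are local in phase space. A table provides only one function of one variable, and an analytic table allows no local perturbations at all. Two ingredients overcome this.

- The string construction and Aubry–Mather theory produce an arc of homoclinic trajectories. Near it, small changes of the table realize arbitrary Hénon-like maps (Section 3).
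- Cauchy integrals along short slits close to the real axis replace cutoff functions (Section 4). The slits move with the unknown trajectories, so no derivatives and no width of analyticity are lost. Schauder's theorem then restores the boundary of the island with an analytic table (Section 5).

Throughout, area-preserving maps preserve orientation. Convergence of smooth maps means $C^\infty$ convergence on compact sets.

## 2. The model island

The construction below, and the robustness of its hyperbolicity, come from [BT], which builds on [K1, Pr].

Let $A=\begin{pmatrix}5&2\\2&1\end{pmatrix}$ act on $\mathbb R^2/\mathbb Z^2$. It is symmetric, has eigenvalues $3\pm2\sqrt2$, and fixes the four half-integer points. Remove these points and divide by $z\mapsto-z$. The result is a sphere with four punctures and a flat metric.

Near each puncture take polar coordinates $(\sqrt{2I},\theta)$, with $\theta\in\mathbb R/\pi\mathbb Z$, and add the circle $I=0$. We get a compact surface $\Sigma$ whose area form is $dI\wedge d\theta$ near the boundary. There, $A$ is the time-one map of a Hamiltonian of the form $Iq(\theta)$. Hence $A$ induces a smooth area-preserving diffeomorphism $F_0$ of $\Sigma$.

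By Moser's theorem for manifolds with boundary [Ba], we may identify $\Sigma$, preserving area, with a planar domain bounded by four round circles. Put $\Gamma=\partial\Sigma$. Extend the four Hamiltonians across $\Gamma$ and cut them off. This extends $F_0$ to an area-preserving diffeomorphism of $\mathbb R^2$. Fix a closed disc $D$ containing $\Sigma$ in its interior.

**Lemma 1.** *There is $\varepsilon_*>0$ with the following property. Let $F:D\to\mathbb R^2$ be a smooth embedding preserving a smooth area form defined on a disc containing $D\cup F(D)$. If $F(\Sigma)=\Sigma$ and $\|F-F_0\|_{C^2(D)}<\varepsilon_*$, then $F|_\Sigma$ has nonzero Lyapunov exponents almost everywhere and is Bernoulli.*

*Proof.* Since $F$ preserves $\Gamma$, near $\Gamma$ we can write $F_0^{-1}F(I,\theta)=(Ia,\theta+b)$, where the functions $a-1$ and $b$ are $C^1$-small. In the polar orthonormal frames of the flat metric, the derivative of this map is
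$$
\begin{pmatrix}\sqrt a+Ia_I/\sqrt a& a_\theta/(2\sqrt a)\\ 2I\sqrt a\,b_I&\sqrt a\,(1+b_\theta)\end{pmatrix}.
$$
This is uniformly close to the identity. Hence $F$ lifts from the interior of $\Sigma$ to a homeomorphism of $\mathbb R^2$ of the form $A+P$. Here $P$ is periodic, has small Lipschitz constant, and vanishes at the half-integer points.

The usual unstable and stable cones are therefore invariant under $DF$ and $DF^{-1}$ respectively, and their vectors are expanded by a factor of at least $5$ in the flat metric. The flat and smooth metrics differ by a factor $O(I^{-1/2})$. Since $\log I$ is integrable, this factor grows subexponentially along almost every orbit. So the exponents are nonzero almost everywhere.

The point $(\frac14,\frac14)$ gives an interior hyperbolic fixed point of $F_0$. Let $p$ be its continuation for $F$. By the Lipschitz Hadamard–Perron theorem, through every point of $\mathbb R^2$ pass a stable and an unstable graph of $A+P$. They are defined over the whole eigenlines of $A$ and have small slope, so every stable graph meets every unstable graph.

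For almost every $z$, the stable graph of $z$ projects into the Pesin stable manifold $W^s(z)$, by the subexponential comparison above. So $W^s(z)$ meets $W^u(p)$. The intersection is transverse: vectors tangent to $W^u(p)$ lie in the unstable cone and grow exponentially, whereas vectors tangent to $W^s(z)$ decay. Likewise, $W^u(z)$ meets $W^s(p)$ transversally for almost every $z$.

We use the criterion of [RRTU]. For a $C^2$ volume-preserving diffeomorphism, if the two sets of points having these transverse intersections with the manifolds of $p$ both have positive measure, then they coincide modulo null sets and form one ergodic component. To apply it, extend $F$ from the disc bounded by the outer circle of $\Gamma$ to an area-preserving diffeomorphism of a closed surface.

Thus $F|_\Sigma$ is ergodic, and the same argument applies to all its powers. By Pesin's theorem [Pe], it is Bernoulli. ∎

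For a function $V$ of one variable, put
$$
H_V(X,Y)=(Y,\,-X+V'(Y)).
$$
Let $\mathcal G$ be the set of finite compositions of maps $H_V$ with $V$ a real polynomial.

**Lemma 2** (Turaev [Tu]). *The set $\mathcal G$ is a group containing $SL(2,\mathbb R)$. Every smooth area-preserving diffeomorphism of $\mathbb R^2$ is a limit of elements of $\mathcal G$.*

*Proof.* We have $H_0^4=\mathrm{id}$ and $H_VH_0^3(X,Y)=(X,Y+V'(X))$. So $\mathcal G$ is a group containing $SL(2,\mathbb R)$. It therefore contains the Hamiltonian flow of any polynomial in one linear form. Every polynomial in two variables is a sum of such polynomials.

An area-preserving diffeomorphism of $\mathbb R^2$ is the time-one map of a time-dependent Hamiltonian. Approximate this Hamiltonian by polynomials and apply the Lie–Trotter formula. ∎

## 3. Homoclinic arcs and renormalization

### 3.1. Modified reflections

We use support-function coordinates, as in [BM]. The pair $(\varphi,p)$ denotes the line $\langle z,e^{i\varphi}\rangle=p$, oriented by $ie^{i\varphi}$. The Liouville form is $d\varphi\wedge dp$.

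The boundary point with outer normal $e^{i\psi}$ is $(h+ih')(\psi)e^{i\psi}$, and we call $\psi$ its *position*. The lines arriving at ($-$) and leaving ($+$) this point at angle $\theta\in(0,\pi)$ are given by the case $a=b=0$ of
$$
\varphi^\pm=\psi\pm\theta,\qquad p^\pm=(h(\psi)+a)\cos\theta\pm(h'(\psi)+b)\sin\theta. \tag{1}
$$
When $a=b=0$ we have $d\varphi^\pm\wedge dp^\pm=-\rho\sin\theta\,d\psi\wedge d\theta$, where $\rho=h+h''$.

Hence, for small $(a,b)$ and incoming lines in a compact set, the incoming line determines $(\psi,\theta)$ by the implicit function theorem, and so determines the outgoing line. We call this map the *$(a,b)$-reflection*, and $\psi$ its position. It depends smoothly on the line and on $(a,b)$, analytically if $h$ is analytic, and continuously on $h\in C^\infty$. By (1):

> **(R)** If $(a,b)=(w(\psi),w'(\psi))$, the $(a,b)$-reflection in $h$ is the true reflection in the table $h+w$.

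Let $\theta_0:J\to(0,\pi)$ be smooth on an interval $J$. Give an incoming or outgoing line of $h$, with true position $x\in J$ and angle $\theta$, the coordinates
$$
(x,y),\qquad y=\rho(x)(\cos\theta-\cos\theta_0(x)).
$$
Then $d\varphi\wedge dp=dx\wedge dy$, and the true reflection is the identity in these coordinates. Put $\mu=2\sin\theta_0$. The $(a,b)$-reflection satisfies
$$
\psi=x+O_1,\qquad x^+=x+O_1,\qquad y^+=y+a\mu'(x)+b\mu(x)+O_2. \tag{2}
$$
Here $O_1$ denotes a smooth function in the ideal $(a,b)$, and $O_2$ one in the ideal $(a,b)\cdot(a,b,y)$.

Indeed, at $y=0$, increasing $p^\pm$ by $\Delta$ with $\varphi^\pm$ fixed increases $y$ by $(1\pm\theta_0')\Delta$ to first order. Formula (2) then follows from
$$
(1+\theta_0')(a\cos\theta_0+b\sin\theta_0)-(1-\theta_0')(a\cos\theta_0-b\sin\theta_0)=a\mu'+b\mu .
$$

We also use Sternberg's normal form [St, BLW]. Near a hyperbolic fixed point with multipliers $\lambda^{\pm1}$, $\lambda>1$, a smooth area-preserving map has the form
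$$
(u,v)\mapsto\big(u/\Lambda(uv),\ v\Lambda(uv)\big),\qquad\Lambda(0)=\lambda, \tag{3}
$$
in suitable smooth area-preserving coordinates.

### 3.2. Tables with a homoclinic arc

**Proposition 3.** *Every table is a limit of tables with the following property. There are a hyperbolic periodic orbit $Q$ with positive multipliers, a nondegenerate compact interval $J$, and a smooth function $\theta_0:J\to(0,\pi)$ such that:*

- *the incoming lines $\{y=0\}$ form a compact arc of $W^u(Q)$, and the outgoing lines $\{y=0\}$ form a compact arc of $W^s(Q)$;*
- *all other bounces of these homoclinic trajectories, and all bounces of $Q$, lie outside $J$.*

*Proof.* Each perturbation below can be taken arbitrarily $C^\infty$-small.

**Step 1: a caustic with hyperbolic periodic points.** By Lazutkin's theorem [La, KP], the table has a smooth caustic of positive curvature and irrational rotation number. Let $c$ be its support function.

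Two tangent lines of the caustic, with normal angles $\varphi_1<\varphi_2=\varphi_1+2\theta<\varphi_1+\pi$, meet at distances $d_1,d_2>0$ from their points of tangency. The sum $d_1+d_2$ minus the length of the intervening arc is
$$
\mathcal L(\varphi_1,\varphi_2)=(c(\varphi_1)+c(\varphi_2))\tan\theta-\int_{\varphi_1}^{\varphi_2}c .
$$
By the string construction, each level $\mathcal L=s>0$ traces a table with this caustic. It depends continuously on $(c,s)$, and our table is one of these.

The billiard induces a circle diffeomorphism $g_s$ on the tangent lines, defined by $\mathcal L(\varphi,g_s\varphi)=s$. Since $\partial_1\mathcal L=-d_1\tan\theta$ and $\partial_2\mathcal L=d_2\tan\theta$, we have
$$
\partial_sg_s>0,\qquad g_s'=d_1/d_2 .
$$
The rotation number is continuous in $s$ and strictly increasing at irrational values. So a small change of $s$ gives a periodic orbit, of rotation number $p/q$, through some point $\varphi_0$.

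Suppose its multiplier is $1$. Replace $c$ by $c+\epsilon\chi'$, where $\chi$ is supported near $\varphi_0$, $\chi(\varphi_0)=\chi'(\varphi_0)=0$ and $\chi''(\varphi_0)=1$. The values of $\mathcal L$ along the orbit do not change, so the orbit persists. One point of tangency moves along its line. In the product $\prod d_1/d_2$, one factor of the numerator and one of the denominator therefore change in opposite directions. The orbit becomes hyperbolic.

The rotation number now equals $p/q$ on an open interval of values of $s$. The set $\{g_s^q(\varphi)=\varphi+2\pi p\}$ is locally a graph $s=s(\varphi)$, whose critical points are the nonhyperbolic periodic points. By Sard's theorem we may choose $s$ so that all periodic points of $g_s$ are hyperbolic.

**Step 2: a heteroclinic cycle.** Take two adjacent periodic points of $g_s$. One belongs to a repelling orbit $P$ and the other to an attracting orbit $Q$. By area preservation, both orbits are saddles of $B$ with positive multipliers. The open arc $\mathcal A$ of the invariant curve between the two points lies in $W^u(P)\cap W^s(Q)$.

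We use the following facts of Aubry–Mather theory [Ban, MF]. Orbits on an invariant graph are action-minimizing, and all periodic minimizers with its rotation number lie on it. Neighbouring periodic minimizers are joined by minimizing heteroclinic orbits in both directions. The translates of a minimizer are totally ordered.

Thus there is a trajectory $\mathcal O$ from $Q$ to $P$. Its bounce points are pairwise distinct, differ from those of $P$ and $Q$, and accumulate only on the latter.

We make $W^u(Q)$ and $W^s(P)$ transverse along $\mathcal O$ by changing the curvature at one bounce, as in [Do]. Suppose they are tangent. By the twist property, there is a bounce of $\mathcal O$, at a position $x_*$, near which $W^s(P)$ is a graph $\theta=\theta_0(x)$. In the corresponding coordinates, $W^u(Q)$ is $y=O((x-x_*)^2)$. Add to $h$ a function that is supported near $x_*$ and equals $\epsilon(x-x_*)^2$ close to $x_*$. By (2), the reflected curve $W^u(Q)$ acquires the slope $2\epsilon\mu(x_*)+O(\epsilon^2)\ne0$.

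We arrange this perturbation as follows. First choose a point of $\mathcal A$ whose trajectory never bounces at $x_*$, and whose position $x_0$ is not a bounce point of $\mathcal O$. This excludes only countably many points. Let $J$ be a small interval around $x_0$, and from now on let $\theta_0$ describe $\mathcal A$ over $J$.

The trajectories through this subarc avoid a neighbourhood of $x_*$, and we place the support of the perturbation there. They remain heteroclinic from $P$ to $Q$. Their other bounces, together with those of $P$, $Q$ and $\mathcal O$, form a compact set disjoint from $J$.

**Step 3: closing the cycle along an arc.** Use (3) at $P$. The $\ell$-th image of a transversal $u=u(v)$, parametrized by $v=\lambda^{-\ell}t$, converges to the curve $t\mapsto(0,t)$. Hence $W^u(Q)$ contains curves of incoming lines
$$
y=y_\ell(x),\quad x\in J,\qquad y_\ell\to0 .
$$
For large $\ell$, all earlier bounces of these lines are close to the compact set of Step 2, and so lie outside $J$.

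Apply the $(a,b)$-reflection to $(x,y_\ell(x))$. Require that its position have a prescribed value $\psi$ and that $y^+=0$. By (2) and $\mu>0$, the implicit function theorem solves these two equations for $(x,b)$ when $(\psi,a)$ is near $(x_0,0)$. This gives
$$
b=b_\ell(\psi,a),\qquad b_\ell\to b_\infty,\qquad b_\infty(\psi,0)=0 .
$$
The solution of $w'=b_\ell(\psi,w)$, $w(x_0)=0$, therefore tends to $0$ on a fixed interval around $x_0$. Multiply it by a fixed cutoff that is supported in $J$ and equals $1$ near $x_0$, and add the result to $h$.

By (R), the new table reflects an arc of $W^u(Q)$ onto an arc of $W^s(Q)$. No other bounce of these trajectories is affected. Shrinking $J$ and redefining $\theta_0$ completes the proof. ∎

### 3.3. Renormalization

The next statement is a billiard version of the rescaling lemmas of [GTS, BT].

**Proposition 4.** *Let $h$ and $J$ be as in Proposition 3, let $x_0\in\operatorname{int}J$, and let $V\in C_c^\infty(\mathbb R)$. Put $\delta=1/k$. There are tables $h_k\to h$, integers $n_k$, exponentially small numbers $\epsilon_k\neq0$, and charts $\Psi_k$ in the space of lines, defined on any given compact set for large $k$, with the following property.*

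*Starting from $\Psi_k(X,Y)$, make $n_k-1$ true reflections in $h_k$, followed by one $(\epsilon_ka,\epsilon_kb/\delta)$-reflection, at position $\psi$. In the chart $\Psi_k$, the result converges as a function of $(X,Y,a,b)$ to*
$$
H_V(X,Y)+(0,b),
$$
*and $(\psi-x_0)/\delta$ converges to $Y$. The first $n_k-1$ bounces lie outside $J$.*

*Proof.* Let $q$ be the period of $Q$. Use (3) for $B^q$ on a square around a point of $Q$, so small that the next $q$ bounces of its points avoid $J$.

A fixed forward iterate of $B$ takes the outgoing arc into $\{v=0\}$, and a fixed backward iterate takes the incoming arc into $\{u=0\}$. By area preservation these iterates have the forms
$$
(x,y)\mapsto\Big(\alpha(x)+O(y),\ \frac{y}{\alpha'(x)}+O(y^2)\Big),\qquad
(\bar x,\bar y)\mapsto\Big(-\frac{\bar y}{\beta'(\bar x)}+O(\bar y^2),\ \beta(\bar x)+O(\bar y)\Big),
$$
where $\alpha'$ and $\beta'$ do not vanish.

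Put $\eta=\lambda^{-k}$. If $y=O(\eta)$, then $\Lambda(uv)^k=\lambda^k(1+O(k\eta))$. The passage from outgoing to incoming lines that makes $k$ steps of (3) therefore satisfies
$$
\beta(\bar x)=\frac{y/\eta}{\alpha'(x)}+O(k\eta),\qquad \bar y/\eta=-\alpha(x)\beta'(\bar x)+O(k\eta). \tag{4}
$$
These estimates hold with all derivatives in $(x,y/\eta)$, wherever $\bar x$ is near $x_0$. The intermediate bounces avoid $J$.

Put $\omega=\alpha'(x_0)\beta'(x_0)$. Define charts by $x=x_0+\delta X$ and
$$
y=\eta\big(\alpha'(x)\beta(x_0)+\omega\delta Y\big)\ \ \text{(outgoing)},\qquad
y=\eta\big(-\alpha(x_0)\beta'(x)+\omega\delta Y\big)\ \ \text{(incoming)}.
$$
Let $\Psi_k$ be the outgoing chart. In these charts, (4) reads $(X,Y)\mapsto(Y,-X)+O(\delta)$.

Take $\zeta\in C_c^\infty(\operatorname{int}J)$ equal to $1$ near $x_0$. Define $h_k=h+w_k$ and $\epsilon_k$ by
$$
\mu w_k=\eta\zeta\cdot\big(\beta(x_0)\alpha+\alpha(x_0)\beta\big)+\eta\omega\delta^2V\Big(\frac{x-x_0}{\delta}\Big),\qquad \epsilon_k=\frac{\eta\omega\delta^2}{\mu(x_0)} .
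$$
For large $k$, $w_k$ is supported in $J$, so (4) is unaffected. Each derivative of $w_k$ is $O(\eta k^C)$ for some $C$, so $h_k\to h$.

The last reflection is the $(w_k(\psi)+\epsilon_ka,\ w_k'(\psi)+\epsilon_kb/\delta)$-reflection in $h$. By (2), both $\psi-x$ and $x^+-x$ are $O(\eta k^C)$, and
$$
y^+=y+(\mu w_k)'(x)+\eta\omega\delta\,(b+O(\delta))+O(\eta^2k^C).
$$
These estimates hold with derivatives in $(X,Y,a,b)$. The first term of $\mu w_k$ accounts exactly for the difference between the two charts. So the last reflection converges to $(X,Y)\mapsto(X,Y+V'(X)+b)$. Composing it with the passage gives the claim. ∎

## 4. Analytic control of a curve

Parametrize the four circles of $\Gamma$ counterclockwise by arclength. This gives a map $\gamma:\mathbb T\to\Gamma$, where $\mathbb T$ is a disjoint union of four circles. Let $\mathbb T_\sigma=\{|\operatorname{Im}t|<\sigma\}$ be its complex neighbourhood.

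For a holomorphic function, write $\|u\|_j=\max_{l\le j}\sup|u^{(l)}|$. Given $r$, let $\mathcal H_\sigma$ be the space of holomorphic functions on $\mathbb T_\sigma$ that are real on $\mathbb T$ and satisfy $\|u\|_r<\infty$. Its closed balls are compact for $\|\cdot\|_{r-1}$. Let $\langle u\rangle$ be the locally constant function equal to the mean of $u$ on each circle.

From now on, $o(1)$ refers to $\sigma\to0$. It is uniform over functions satisfying the stated bounds.

### 4.1. A holomorphic substitute for a cutoff

**Lemma 5.** *Fix $r\geq2$, $T>0$, a bounded open interval $U$, and a real function $\chi\in C_c^\infty(U)$. Put $\Pi=U+i(-\sigma,\sigma)$ and write $\chi$ also for $\chi(\operatorname{Re}t)$. Let $\xi$ and $v$ be holomorphic on $\Pi$ and real on $U$. Assume that*
$$
\operatorname{Re}\xi'\ge4,\qquad \|\xi'\|_{r-1}\le M,\qquad \|v\|_r\le M,\qquad \operatorname{diam}\xi(\Pi)<T .
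$$
*Then there is a $T$-periodic function $\kappa$, real on $\mathbb R$ and holomorphic off the slits $\xi(\operatorname{supp}\chi\pm i\sigma)+T\mathbb Z$, such that off the slits, for $0\le j\le r$,*
$$
\kappa^{(j)}(x)=\begin{cases}\mathcal D^j(\chi v)(t)+o(1),&x=\xi(t),\ t\in\Pi,\\ o(1),&x\notin\xi(\Pi)+T\mathbb Z.\end{cases} \tag{5}
$$
*Here $\mathcal D=\xi'(t)^{-1}\partial$ and $\partial=\partial/\partial(\operatorname{Re}t)$.*

*Proof.* Since $\Pi$ is convex and $\operatorname{Re}\xi'\geq4$, the map $\xi$ is bi-Lipschitz on $\overline\Pi$. Put $K(z)=\frac\pi T\cot\frac{\pi z}T$ and
$$
\kappa(x)=\frac1{2\pi i}\int_{\partial\Pi}\chi\,v(t)\,K(\xi(t)-x)\,\xi'(t)\,dt . \tag{6}
$$
Only the horizontal sides contribute. Periodicity, holomorphy and reality follow at once.

To prove (5) we may assume that $v$ and $\xi$ are smooth on $\overline\Pi$. Otherwise, use slightly thinner rectangles and pass to the limit. Integration by parts along the horizontal sides shows that $\kappa^{(j)}$ is given by (6) with $\chi v$ replaced by $\mathcal D^j(\chi v)$.

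For $j\le r$ we have $\mathcal D^j(\chi v)=\sum_{l\le j}\chi^{(l)}v_{jl}$, where the $v_{jl}$ are holomorphic and bounded independently of $\sigma$. So $\bar\partial\,\mathcal D^j(\chi v)$ is also bounded independently of $\sigma$. The Cauchy–Pompeiu formula now gives (5), with an error at most
$$
C\iint_{\xi(\Pi)}|K(z-x)|\,dA(z)=O(\sqrt\sigma).
$$
The last estimate holds because $\xi(\Pi)$ has area $O(\sigma)$ and $|K(z)|\le C(1+\operatorname{dist}(z,T\mathbb Z)^{-1})$. ∎

### 4.2. The control proposition

**Proposition 6.** *For every sufficiently large $r$ there are $G_1,\dots,G_m\in\mathcal G$ and constants $L_0,C_0,\varepsilon_0>0$ with the following property. Put $X_i=\mathrm{pr}_1\circ G_i\circ\gamma$. Let $T>0$ and $c_1,\dots,c_m\in\mathbb R$ be such that the windows $W_i=c_i+[-L_0,L_0]$ embed disjointly in $\mathbb R/T\mathbb Z$. Let $\sigma$ be sufficiently small.*

*To all $g,\xi_1,\dots,\xi_m\in\mathcal H_\sigma$ satisfying*
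$$
\langle g\rangle=0,\qquad\|\xi_i-c_i-X_i\|_r\le\varepsilon_0,
$$
*one can assign a $T$-periodic real-analytic function $f:\mathbb R\to\mathbb R$ such that:*

- **(a)** *$\|f\|_{C^r(\mathbb R)}\le C_0\|g\|_r$. The functions $f\circ\xi_i$ and $f'\circ\xi_i$ extend from $\mathbb T$ to elements of $\mathcal H_\sigma$ of norm at most $C_0\|g\|_r$.*
- **(b)** *$\big\|g-\sum_iX_i'\cdot(f'\circ\xi_i)\big\|_r\le\frac14\|g\|_r$.*
- **(c)** *$f$ extends holomorphically to the set where $|\operatorname{Im}x|<\sqrt\sigma$ and $\operatorname{Re}x\notin\bigcup W_i+T\mathbb Z$. There its derivatives of orders $0,\dots,r+1$ are $o(1)\|g\|_r$.*
- **(d)** *$f\in C^1(\mathbb R)$ depends continuously on $(g,\xi_1,\dots,\xi_m)$ in the norm $\|\cdot\|_{r-1}$.*

The constants do not depend on $T$ or on the $c_i$. The threshold for $\sigma$ does.

*Proof.* The construction will be linear in $g$, so assume $\|g\|_r=1$.

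**Step 1: projections with a dominant sheet.** Fix $t_0\in\mathbb T$. Let $\pi_0$ be the orthogonal projection onto the direction $\gamma'(t_0)$. Then $|(\pi_0\gamma)'|\le1$, and $\pi_0\gamma$ is strictly increasing on an arc $U'$ around $t_0$.

Take an area-preserving diffeomorphism that fixes $\gamma(t_0)$, preserves $\Gamma$, stretches it by the factor $5$ at that point, and fixes $\Gamma\setminus\gamma(U')$ pointwise. For example, cut off the Hamiltonian $(\log 5)uv$ in Darboux coordinates with $\Gamma=\{v=0\}$. Let $G$ be this map followed by the rotation whose first coordinate is $\pi_0$.

Put $X=\mathrm{pr}_1G\gamma$. It is increasing on $U'$ and equals $\pi_0\gamma$ outside $U'$. So, for a small open arc $U\ni t_0$ and any compact $K\subset U$,
$$
X'>4\ \text{ on }\overline U,\qquad |X'(t)|<2\ \text{ whenever } t\notin U \text{ and } X(t)\in X(K). \tag{7}
$$
By compactness, (7) is a $C^1$-open condition on $X$.

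Cover $\mathbb T$ by finitely many such arcs $U_1,\dots,U_{m_1}$, and take a subordinate partition of unity $\chi_i$. By Lemma 2 there are $G_i\in\mathcal G$ such that $X_i$ satisfies (7) for $U_i$ and $K_i=\operatorname{supp}\chi_i$. On each circle, $X_i$ is a trigonometric polynomial. Let $r\ge3$ satisfy $m_12^{-r}\le1/40$.

**Step 2: high frequencies.** Put $\Pi_i=U_i+i(-\sigma,\sigma)$. If $\varepsilon_0\le 1$ and $\sigma$ are small, then (7) and compactness give the following two facts.

- On $\Pi_i$ we have $\operatorname{Re}\xi_i'\ge4$ and $|X_i'|\ge4$.
- Suppose that $t\in\mathbb T_\sigma\setminus\Pi_i$, that $s\in\overline\Pi_i$ with $\operatorname{Re}s\in K_i$, and that $\xi_i(t)=\xi_i(s)$. Then $|\xi_i'|\le2$ and $|X_i'|\le2$ on the vertical segment through $t$.

In the second situation,
$$
4|\operatorname{Im}s|\le|\operatorname{Im}\xi_i(s)|=|\operatorname{Im}\xi_i(t)|<2\sigma ,
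$$
so $|\operatorname{Im}s|<\sigma/2$. Also, $\xi_i$ is injective on $\overline\Pi_i$. Hence $\xi_i(\mathbb T_\sigma)$ avoids the slits $\xi_i(K_i\pm i\sigma)$.

Let $g^\sharp\in\mathcal H_\sigma$ with $\|g^\sharp\|_r\le2$. Let $\kappa_i$ be given by Lemma 5 for $\chi_i$, $\xi_i$ and $v=g^\sharp/X_i'$. Then
$$
R_i=X_i'\cdot(\kappa_i\circ\xi_i)
$$
is holomorphic on all of $\mathbb T_\sigma$. On $\Pi_i$, the chain rule, formula (5) and the identity $\partial=\xi_i'\mathcal D$ give
$$
R_i^{(j)}=\partial^j(\chi_ig^\sharp)+o(1),\qquad j\le r .
$$

Now let $t\notin\Pi_i$. If there is no point $s$ as in the second fact, then $R_i^{(j)}(t)=o(1)$ for all $j\le r$. Otherwise, $R_i^{(j)}(t)=O(\|g^\sharp\|_{r-1})+o(1)$ for $j<r$, and
$$
R_i^{(r)}(t)=\chi_i(s)\,\frac{X_i'(t)}{X_i'(s)}\Big(\frac{\xi_i'(t)}{\xi_i'(s)}\Big)^r(g^\sharp)^{(r)}(s)+O(\|g^\sharp\|_{r-1})+o(1).
$$
The first term has modulus at most $2\cdot2^{-r}$. Since $\sum\chi_i=1$, summing over $i$ gives
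$$
\Big\|g^\sharp-\sum_{i\le m_1}R_i\Big\|_r\le\frac1{20}+C_1\|g^\sharp\|_{r-1}+o(1). \tag{8}
$$
The constant $C_1$ depends only on $r$ and on the $X_i$ and $\chi_i$.

**Step 3: low frequencies.** Let $g^\flat$ be the Fejér mean of $g$ on each circle, and put $g^\sharp=g-g^\flat$. A Fejér mean is an average of real translates, so $\|g^\sharp\|_r\le2$. For the same reason we can fix its order, independently of $\sigma$, so that $C_1\|g^\sharp\|_{r-1}\le1/20$.

The function $g^\flat$ lies in a bounded subset of a fixed finite-dimensional space of trigonometric polynomials with zero means. Each basis element of this space has a primitive on $\mathbb T$. Approximate that primitive in $C^{r+1}$ by the restriction to $\Gamma$ of a polynomial on $\mathbb R^2$, and write the polynomial as a sum of polynomials in single linear forms.

This gives rotations $G_{m_1+1},\dots,G_m$ and polynomials $P_i$ of one variable, depending linearly on $g^\flat$, such that
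$$
\Big\|g^\flat-\sum_{i>m_1}X_i'\,P_i(X_i)\Big\|_{C^r(\mathbb T)}\le\frac1{20}.
$$
By finite-dimensionality, the same bound holds in $\|\cdot\|_r$ up to $o(1)$. After decreasing $\varepsilon_0$, we get
$$
\Big\|g^\flat-\sum_{i>m_1}X_i'\,P_i(\xi_i-c_i)\Big\|_r\le\frac1{10}+o(1). \tag{9}
$$

**Step 4: assembling $f$.** Take $L_0>4+\max_i\max_{\mathbb T}|X_i|$. Let $\zeta$ be a cutoff that equals $1$ on $[-L_0+2,L_0-2]$ and is supported in $(-L_0,L_0)$. Let $\zeta_1$ be smooth, supported in $(L_0-1,L_0)$, with integral $1$. Put
$$
\mu_i=\int_{U_i}\chi_i\frac{g^\sharp}{X_i'}\,\xi_i'\,dt\quad(i\le m_1),\qquad \mu_i=\int\zeta P_i\quad(i>m_1).
$$
Let $u$ be the $T$-periodization of
$$
\sum_{i>m_1}(\zeta P_i)(x-c_i)-\sum_{i\le m}\mu_i\,\zeta_1(x-c_i).
$$
The function $u$ lies in a bounded subset of a fixed finite-dimensional space of smooth functions. Let $u_\sigma$ be its Fourier series truncated at order $\sigma^{-1/2}$. Dominated convergence of the Fourier series gives
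$$
u_\sigma^{(j)}(x)=u^{(j)}(\operatorname{Re}x)+o(1)\qquad(|\operatorname{Im}x|\le\sqrt\sigma,\ j\le r). \tag{10}
$$

By (5) and (10), on the real line $\sum\kappa_i+u_\sigma$ is $o(1)$-close in $C^r$ to a function supported in the windows. That function has integral zero over each window, by the choice of the $\mu_i$. Its $C^r$ norm is bounded independently of $T$ and the $c_i$. In particular, the mean of $\sum\kappa_i+u_\sigma$ is $o(1)$.

Subtract this mean, and let $f$ be the primitive that vanishes at a fixed point outside the windows. Then $f$ is periodic and real-analytic, and it is $o(1)$ outside the windows. All slits lie over the interiors of the windows. So (5) and (10) give (c) and the first bound in (a).

On $\mathbb T_\sigma$ we have $|\operatorname{Re}\xi_i-c_i|<L_0-2$ and $\operatorname{Im}\xi_i=O(\sigma)$. Thus, up to $o(1)$ in $\|\cdot\|_r$,
$$
f'\circ\xi_i=\kappa_i\circ\xi_i\quad(i\le m_1),\qquad f'\circ\xi_i=P_i(\xi_i-c_i)\quad(i>m_1).
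$$
This gives the bound on $f'\circ\xi_i$ in (a). Integrating $(f\circ\xi_i)'=(f'\circ\xi_i)\xi_i'$ from the real circle gives the extension of $f\circ\xi_i$ and its bound.

By (8) and (9), the left side of (b) is at most $\frac15+o(1)$. Finally, (d) follows from (6), because the slits stay at distance at least $4\sigma$ from the real line. ∎

## 5. Proof of the theorem

By Proposition 3 we may assume that $h_0$ has a homoclinic arc. Increase $r$ if necessary, and fix $G_1,\dots,G_m,L_0,C_0,\varepsilon_0$ from Proposition 6. In this section, $C$ denotes constants depending only on these data and on $r$, $F_0$ and $D$.

We choose, in this order: a small number $\nu>0$, a potential $V$, a large integer $k$, analytic approximations of the table and the chart, and finally $\sigma$.

### 5.1. The controlled model

For $z\in\mathbb R^2$ and $b\in\mathbb R^m$, put
$$
z_0=z,\qquad z_i=G_i^{-1}\big(G_i(z_{i-1})+(0,b_i)\big).
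$$
Define the polynomial maps
$$
Z^0(z,b)=z_m,\qquad \Xi_i^0(z,b)=\mathrm{pr}_1G_i(z_{i-1}).
$$
If $\gamma(t)$ lies on the circle with centre $o$ and radius $R$, put $d_t(z)=(|z-o|^2-R^2)/2R$. Then
$$
Z^0(z,0)=z,\qquad \Xi_i^0(\gamma(t),0)=X_i(t),\qquad d_t\big(Z^0(\gamma(t),b)\big)=-\sum_iX_i'(t)b_i+O(|b|^2). \tag{11}
$$
For the last formula, note that $(DG_i)^{-1}(0,1)=(-\partial_Y,\partial_X)(\mathrm{pr}_1G_i)$. The outward normal component of this vector at $\gamma(t)$ is $-X_i'(t)$.

### 5.2. Realizing the model approximately

By Lemma 2, choose $G_0\in\mathcal G$ very close to $F_0$ in $C^r(D)$. Write each of
$$
G_0,\ G_1,\ G_1^{-1},\ \dots,\ G_m,\ G_m^{-1}
$$
as a nonempty product of generators. Applying them in this order gives a word $H_{V_N}\circ\dots\circ H_{V_1}$. For $1\le i\le m$, let $l_i$ be the index of the last letter of $G_i$. If $(0,b_i)$ is added after letter $l_i$ for each $i$, the word computes $Z^0(G_0z,b)$.

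We encode this word in a single potential. Choose $L>L_0$ strictly larger than the absolute values of all coordinates occurring in the computation, for $z\in D$ and $|b_i|\le1$. Put $e_l=3Ll$ for $1\le l\le N$, and extend this sequence $N$-periodically. Choose $V\in C_c^\infty(\mathbb R)$ with
$$
V'(e_l+x)=e_{l-1}+e_{l+1}+V_l'(x)\qquad(|x|\le L,\ 1\le l\le N).
$$
On the relevant sets,
$$
H_V\big((e_{l-1},e_l)+z\big)=(e_l,e_{l+1})+H_{V_l}(z).
$$
So $H_V^N$ is conjugate to the word by the translation by $(e_0,e_1)$.

Apply Proposition 4 to $V$. Put
$$
n=Nn_k,\qquad T=2\pi/\delta,\qquad c_i=e_{l_i},\qquad \Psi=\Psi_k(\,\cdot+(e_0,e_1)).
$$
We regard $\Psi$ as a chart on a fixed disc $D'$ whose interior contains $[-L,L]^2$.

Follow the line $\Psi(z)$, $z\in D$, through $n$ bounces. Call the bounces numbered $l_in_k$ *marked*. Relabel the bounces so that $1,\dots,m$ are the marked ones. At bounce $j$, use the $(\epsilon_ka_j,\epsilon_kb_j/\delta)$-reflection, and write $\mathbf a=(a_j,b_j)_{j\le n}$.

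Let $Z(z,\mathbf a)$ be the final line, read in the chart $\Psi$. Let $\Xi_j(z,\mathbf a)$ be a continuous real lift of the rescaled position $(\psi_j-x_0)/\delta\in\mathbb R/T\mathbb Z$. For large $k$, these functions are smooth near the compact set
$$
\mathcal P=D\times[-1,1]^{2m}\times\{0\}\subset\mathbb R^2\times\mathbb R^{2n}.
$$
Proposition 4 lets us choose $G_0$, and then $k$, so that the following hold.

- **(i)** The maps $Z$ and $\Xi_i-c_i$, for $i\le m$, are at $C^r(\mathcal P)$-distance less than $\nu^2$ from $Z^0(F_0z,b)$ and $\Xi_i^0(F_0z,b)$ respectively. Only derivatives in $z$ and in the marked variables are involved here.
- **(ii)** For $j>m$, the set $\Xi_j(\mathcal P)$ is disjoint from $\bigcup W_i+T\mathbb Z$.
- **(iii)** The quantity $\|h_k-h_0\|_{C^r}+|\epsilon_k|\delta^{-r}$ is as small as we wish.

For (ii), note that an unmarked bounce either lies outside $J$, or has rescaled position within $L$ of some $e_l$ with $l\notin\{l_1,\dots,l_m\}$.

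Now fix $k$. Approximate $h_k$ by a trigonometric polynomial $h_*$, and $\Psi$ by a real-analytic embedding of $D'$, so closely that (i)–(iii) persist. We keep the notation $\Psi,Z,\Xi_j$. The maps $Z$ and $\Xi_j$ are now holomorphic on a complex neighbourhood of $\mathcal P$, which does not depend on $\sigma$.

Choose compact intervals $I_j$ containing $\Xi_j(\mathcal P)$ in their interiors, and disjoint from $\bigcup W_i+T\mathbb Z$ when $j>m$. Finally, choose a real-analytic parametrization $\gamma_0:\mathbb T\to\Gamma$ with
$$
\|F_0\circ\gamma_0-\gamma\|_{C^r}<\nu^2 .
$$

### 5.3. The fixed point

Let $\mathcal K$ be the set of $(g,\xi_1,\dots,\xi_n)\in\mathcal H_\sigma^{n+1}$ such that
$$
\begin{aligned}
&\langle g\rangle=0,\quad \|g\|_r\le\nu;\\
&\|\xi_i-c_i-X_i\|_r\le\varepsilon_0&&(i\le m);\\
&\|\xi_j\|_r\le M,\quad \xi_j(\mathbb T)\subset I_j&&(j>m).
\end{aligned}
$$
The large constant $M$ is fixed below, independently of $\sigma$. The set $\mathcal K$ is nonempty, convex, and compact for $\|\cdot\|_{r-1}$.

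Given a point of $\mathcal K$, take $f$ from Proposition 6 and put
$$
\mathbf a(t)=\big(f(\xi_j(t)),\,f'(\xi_j(t))\big)_{j\le n}.
$$
By (a), the marked components of $\mathbf a$ have norm at most $C_0\nu$, which we may assume is less than $1$. For $j>m$ we have $|\operatorname{Im}\xi_j|\le M\sigma<\sqrt\sigma$, and $\operatorname{Re}\xi_j$ lies within $M\sigma$ of $I_j$. By (c), the unmarked components have norm $o(1)$.

For $t\in\mathbb T_\sigma$, the point $(\gamma_0(t),\mathbf a(t))$ is therefore $o(1)$-close to $\mathcal P$. So we may define elements of $\mathcal H_\sigma$ by
$$
\hat\xi_j(t)=\Xi_j(\gamma_0(t),\mathbf a(t)),\qquad E(t)=d_t\big(Z(\gamma_0(t),\mathbf a(t))\big),\qquad \hat g=g+E-\langle E\rangle ,
$$
where $d_t$ is extended to complex arguments as a polynomial.

Differentiate these compositions up to $r$ times. Terms containing a derivative of an unmarked component of $\mathbf a$ are $o(1)$. In the other terms, (i) and the choice of $\gamma_0$ let us replace $Z(\gamma_0(t),\cdot)$ and $\Xi_i(\gamma_0(t),\cdot)-c_i$ by $Z^0(\gamma(t),\cdot)$ and $\Xi_i^0(\gamma(t),\cdot)$. The error is at most $C\nu^2+o(1)$. By (11),
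$$
\|\hat\xi_i-c_i-X_i\|_r\le C\nu+o(1),\qquad \Big\|E+\sum_{i\le m}X_i'\cdot(f'\circ\xi_i)\Big\|_r\le C\nu^2+o(1).
$$
Since $\hat g=(g+E)-\langle g+E\rangle$, property (b) gives
$$
\|\hat g\|_r\le2\|g+E\|_r\le\frac\nu2+C\nu^2+o(1).
$$
The constant $C$ is independent of $V$ and $k$. So, if $\nu$ was chosen small at the outset and $\sigma$ is small, then $\hat g$ and the marked $\hat\xi_i$ satisfy the conditions defining $\mathcal K$.

Now let $j>m$. As long as all components of $\mathbf a$ have norm at most $1$, the chain rule bounds $\|\hat\xi_j\|_r$ by a constant independent of $M$ and $\sigma$. Take $M$ larger than this constant, and then take $\sigma$ small. We also have $\hat\xi_j(\mathbb T)\subset I_j$ for small $\sigma$.

Thus $(g,\xi)\mapsto(\hat g,\hat\xi)$ maps $\mathcal K$ into itself. It is continuous. Indeed, by (d), convergent inputs give outputs that converge pointwise on $\mathbb T$, and compactness of $\mathcal K$ together with the identity theorem gives convergence in $\|\cdot\|_{r-1}$.

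By Schauder's theorem there is a fixed point. For the corresponding function $f$ and for real $t$,
$$
\xi_j(t)=\Xi_j(\gamma_0(t),\mathbf a(t))\ \text{ for all }j,\qquad E\text{ is constant on each circle.} \tag{12}
$$

### 5.4. The analytic table

Define
$$
h(x)=h_*(x)+\epsilon_k\,f\Big(\frac{x-x_0}{\delta}\Big).
$$
This function is $2\pi$-periodic and real-analytic. By (iii) and (a), it is a table and $\|h-h_0\|_{C^r}<\varepsilon$. Let $B$ be its billiard map.

**The map $F=\Psi^{-1}B^n\Psi$ is defined on $D$ and is $C^2$-close to $F_0$.** For $z\in D$, consider the system
$$
x_j=\Xi_j\big(z,(f(x_l),f'(x_l))_{l\le n}\big),\qquad j=1,\dots,n. \tag{13}
$$
By (a) and (c), its right side maps the box $\prod I_j$ into itself. Brouwer's theorem gives a solution. By (R), this solution lists the rescaled positions of the true trajectory of $\Psi(z)$ in the table $h$. So the $x_j$ are smooth functions of $z$ modulo $T$, and
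$$
F(z)=Z\big(z,(f(x_l(z)),f'(x_l(z)))_{l\le n}\big).
$$

For $s=1,2$, let $A_s$ and $A_s'$ be the suprema of the $s$-th derivatives of the marked and unmarked $x_j(z)$, respectively. Differentiate (13), first for $s=1$ and then for $s=2$. Using (i), (a) and (c), we get
$$
A_s\le C+C\nu A_s+o(1)(1+A_s'),\qquad A_s'\le C'(1+A_s)+o(1)A_s' ,
$$
where $C'$ is independent of $\sigma$. Hence $A_s\le C$, and $A_s'$ stays bounded as $\sigma\to0$.

The marked arguments of $Z$ in the formula for $F$ are therefore $O(\nu)$ in $C^2(D)$, and the unmarked ones are $o(1)$. By (i) and (11),
$$
\|F-F_0\|_{C^2(D)}\le C\nu+o(1)<\varepsilon_* .
$$

**The map $F$ preserves $\Sigma$.** By (12) and (R), $F(\gamma_0(t))=Z(\gamma_0(t),\mathbf a(t))$. Since $E$ is locally constant, $F$ maps each circle of $\Gamma$ into a concentric circle. As $F$ is an embedding of $D$, it maps the enclosed disc onto the corresponding concentric disc.

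The map $F$ preserves the area form $\Psi^*(d\varphi\wedge dp)$, so these two nested discs have equal area and coincide. Thus $F$ preserves each circle of $\Gamma$, and $F(\Sigma)=\Sigma$.

By Lemma 1, $F|_\Sigma$ has nonzero Lyapunov exponents almost everywhere and is Bernoulli. The set $S=\Psi(\Sigma)$ has real-analytic boundary, and $\Psi$ conjugates $F|_\Sigma$ to $B^n|_S$. This proves the theorem. ∎
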